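\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,parskip}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[numbers]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\epsi}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\uni}{\mathcal U}
\newcommand{\code}{\mathcal C}
\newcommand{\smmc}{\textsc{SMMC}}
\newcommand{\capl}{\textsc{CappedLevels}}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Nearly Tight Bounds for Matroid-Constrained\\ Submodular Maximization in a Single Pass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well a non-negative submodular function can be maximized in one pass over a stream.
Under a size constraint, the optimal ratio is $2$. Under a matroid constraint of rank $k$, it was
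known only to lie between $2$ and $3.147$ for monotone functions, and between $2$ and $5.205$ in
general. We prove that matroids are strictly harder than size constraints: for some $\delta>0$, no
single-pass algorithm with $k^{1+\delta}$ bits of memory has ratio $2.904$. The bound is
unconditional. It allows randomization and unlimited computation, and it holds for a coverage
function and a partition matroid that are both known in advance. We complement it with a
deterministic single-pass algorithm that stores $O(k\log k)$ elements and, with unlimited
computation, has ratio $3.147$ without monotonicity. Hence the optimal single-pass ratio lies between
$2.904$ and $3.147$, for monotone and non-monotone functions alike.
\end{abstract}

\textbf{Keywords:} Submodular Maximization, Streaming Algorithms, Matroids, Lower Bounds

\section{Introduction}\label{sec:intro}
Many selection tasks, such as summarizing a data set, have an objective with diminishing returns and
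an input that is too large to store. \citet{CK23} asked what can be achieved for such tasks under a
size constraint when the algorithm is deterministic, runs in linear time, or reads its input only
once. We take up the last of these restrictions, and ask whether the guarantees available for size
constraints survive when the budget is divided among categories.

\textbf{Submodularity and Problem Definition.}
Let $\uni$ be a ground set of size $n$. A function $f:2^{\uni}\to\mathbb R_{\ge0}$ is
\emph{submodular} if $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B$, and \emph{monotone} if adding
elements never lowers it. In matroid-constrained submodular maximization (\smmc), we are given $f$ and
a matroid of rank $k$, and we seek an independent set of largest value $\opt$. A size constraint is
the uniform matroid. In the \emph{partition matroids} used here, $\uni$ is split into $k$ parts and a
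solution contains at most one element of each. An algorithm has \emph{ratio} $\alpha\ge1$ if its
output $S$ satisfies $\opt\le\alpha f(S)$, with $\E f(S)$ in place of $f(S)$ if it is randomized.

\textbf{The Streaming Model.}
Elements arrive one at a time in adversarial order. After the last one, the algorithm must return an
independent set of elements that arrived, and $\opt$ is the best value of such a set. The usual target
for the memory is $k\,\mathrm{polylog}(n)$, which is close to the size of the answer.

\textbf{Size vs.\ Matroid Constraints.}
Offline, it is hard to tell the two constraints apart. For monotone functions, the optimal ratio in
polynomial time is $e/(e-1)$ under both \citep{NW78,CCPV11}. For general functions, both optimal
ratios lie between $2.125$ and $2.155$; see \citep{CGLSZ26} and the references there. In a single
pass, the optimal ratio for a size constraint is $2$. It is approached by \citet{BMKK14} for monotone
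functions and, with exhaustive post-processing, by \citet{AEFNS20} for general ones, and it cannot be
improved \citep{FNSZ20}.

\textbf{Prior State of the Art for Matroids.}
For monotone functions, \citet{CK15} obtained ratio $4$. For general functions, \citet{FKK18}
obtained $5.828$. These were improved to $3.147$ and $5.205$ by \citet{FLNSZ22}. We know of no lower
bound above $2$ for a single matroid, and ratio $2$ is attainable for monotone functions if the memory
may be exponential in $k$ \citep{HKMY22}. This leaves two questions.
\textit{Q1: Can a single-pass algorithm with small memory approach ratio $2$ under every matroid
constraint? Q2: If not, how much is lost, and how much of the loss is due to non-monotonicity?}

\begin{table}[t]
\caption{Single-pass bounds for \smmc, omitting $\epsi$ terms. Lower bounds for monotone functions
also apply to general functions.}\label{table:cmp}
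\begin{center}
\begin{tabular}{lllll}\toprule
Reference & Type & Ratio & Objective & Time\\ \midrule
\citep{CK15} & algorithm & $4$ & monotone & polynomial\\
\citep{FLNSZ22} & algorithm & $3.147$ & monotone & polynomial\\
\citep{FKK18} & algorithm & $5.828$ & general & polynomial\\
\citep{FLNSZ22} & algorithm & $5.205$ & general & polynomial\\
\citep{FNSZ20,HKMY22} & lower bound & $2$ & monotone & unlimited\\ \midrule
Theorem~\ref{thm:lb} & lower bound & $2.904$ & coverage & unlimited\\
Theorem~\ref{thm:ub} & algorithm & $3.147$ & general & exponential\\ \bottomrule
\end{tabular}
\end{center}
\end{table}

\textbf{Contributions.}
Our main result answers Q1 in the negative. Define
\begin{equation}\label{eq:mu}
\mu=\int_0^\infty e^{-t-\sqrt{2t}}\,dt=1-\int_0^\infty e^{-z-z^2/2}\,dz=0.34432\ldots
\end{equation}
For every $\epsi>0$, we show that ratio $1/\mu-\epsi$ requires $k^{1+\Omega_\epsi(1)}$ bits of memory
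(Theorem~\ref{thm:lb}). Here $1/\mu=2.9042\ldots$, and the instance has $n\le k^2$ elements. The bound
holds for coverage functions under a partition matroid. It separates matroids from size constraints,
and it shows that the monotone algorithm of \citep{FLNSZ22} is within $9\%$ of the best possible
ratio.

Second, we give a deterministic single-pass algorithm \capl{} with ratio $3.147$ for all non-negative
submodular functions (Theorem~\ref{thm:ub}). Its running time is exponential, so its role is to
delimit what a memory lower bound can show. Together, the two theorems answer Q2 up to the interval
$[2.904,3.147]$. We do not determine the exact constant. Table~\ref{table:cmp} compares the results
with earlier ones.

\subsection{Related Work}\label{sec:rw}
\textbf{Lower Bounds for Size Constraints.}
\citet{FNSZ20} prove the bound of $2$ by hiding one optimal element in each of many batches of
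indistinguishable elements, where later batches depend on the hidden elements of earlier ones. The
steps inside one phase of our stream implement this idea. We realize it with independent random
subsets, in the spirit of the partition systems of \citet{Feige98}.

\textbf{Lower Bounds for Matchings.}
Streaming lower bounds for matchings use graphs with many large induced matchings, which are indexed
by nearly orthogonal directions \citep{FLNRRS02,GKK12}. \citet{Kap13} obtains the bound $e/(e-1)$ by
repeatedly thinning one side of the graph along a hidden direction. Our phases follow his scheme; see
\citep{AJX26} for a general framework of this kind. For submodular objectives under a bipartite
matching constraint, which is an intersection of \emph{two} matroids, a bound of $2.69$ appears in
\citep{FNSZ22}.

Used alone, the batches give $2$ and the thinning gives $e/(e-1)$. What is new here is a composition in
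which they reinforce each other, together with a dual certificate that evaluates it. We also replace
the induced matchings by tilings that are only approximately induced. This gives memory $k^{1+\delta}$
in place of the $k^{1+\Omega(1/\log\log k)}$ of the matching bounds.

\textbf{Single-Pass Algorithms.}
The constant $3.147$ first arose in the online algorithm of \citet{CHJKT18} for partition matroids.
\citet{FLNSZ22} reach it for all matroids by maintaining a fractional solution organized into levels.
Our algorithm uses their levels. It handles non-monotonicity as \citet{AEFNS20} do for size
constraints, by keeping every coordinate small and searching the stored elements at the end. The
disjoint candidate solutions of \citet{CK23} serve the same purpose as the small coordinates.

\subsection{Preliminaries}\label{sec:prelim}
We write $[r]=\{1,\ldots,r\}$, and $\mathbb Z_q$ for the integers modulo $q$. In a \emph{coverage
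function}, each element is a subset of a finite set of weighted points, and $f(S)$ is the weight of the
union of the members of $S$. Such functions are monotone and submodular.

\textbf{Memory.}
For the lower bound, an algorithm \emph{uses $B$ bits} if it is in one of at most $2^B$ states between
consecutive arrivals. We do not charge for computation, for random bits, or for access to $f$ and the
matroid on all of $\uni$. The stream is a subset of $\uni$, so the algorithm's only difficulty is to
remember which elements arrived.

\textbf{Multilinear Extension.}
For $a\in[0,1]^{\uni}$, let $F(a)$ be the expected value of $f$ on a set that contains each $u$
independently with probability $a_u$. The derivative $\partial_uF(a)$ does not depend on $a_u$ and is
non-increasing in the other coordinates. We write $\vee$ for the coordinatewise maximum.
Section~\ref{sec:ub} uses two known facts about non-negative submodular functions.
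\begin{itemize}
\item[(F1)] If $a_u\le p$ for all $u$, then $F(a\vee\one_O)\ge(1-p)f(O)$ for every set $O$
\citep[Lemma 2.2]{BFNS14}.
\item[(F2)] If $a$ lies in the matroid polytope, then some independent subset of the support of $a$
has value at least $F(a)$ (pipage rounding; \citep[Appendix B]{Von13}).
\end{itemize}

\textbf{Organization.}
Section~\ref{sec:tile} presents the tilings. Section~\ref{sec:lb} builds the hard stream from them
and proves the lower bound. Section~\ref{sec:ub} presents the algorithm. The appendices contain all
proofs that are not in the main text.

\section{A Family of Tilings}\label{sec:tile}
We first construct many tilings of one space. In each of them, the tiles are attached to a small set
of positions and together cover the whole space. The tiles attached to those same positions in any
other direction stay almost entirely inside a small region.

\textbf{Construction.}
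Fix an integer $q\ge4$, and let $\ell$ be large. Let $\Omega=\mathbb Z_q^{[\ell]\times[2q]}$. For a
\emph{position} $x\in\Omega$ and a \emph{direction} $d\in[2q]^\ell$, define
\begin{align*}
d(x)&=\textstyle\sum_{i=1}^{\ell}x(i,d_i)\in\mathbb Z_q,\\
L(x,d)&=\{(y,i)\in\Omega\times[\ell] : y\text{ agrees with }x\text{ outside coordinate }(i,d_i)\}.
\end{align*}
The tile $L(x,d)$ contains a $q/|\Omega|$ fraction of $\Omega\times[\ell]$. For uniform $x$, the label
$d(x)$ is uniform in $\mathbb Z_q$.

\begin{lemma}\label{lemm:tile}
There is a set $\code$ of $D=\lfloor e^{\ell/(12q)}\rfloor$ directions such that, for every
$d\in\code$:
\begin{enumerate}
\item the tiles $L(x,d)$ with $d(x)=0$ partition $\Omega\times[\ell]$;
\item if $d(x)=0$ and $d'\in\code\setminus\{d\}$, then at most a $1/q$ fraction of the pairs
$(y,i)\in L(x,d')$ have $d(y)\ne0$.
\end{enumerate}
\end{lemma}

\textbf{Proof Overview.}
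Take $\code$ to be an error-correcting code. Changing coordinate $(i,d_i)$ runs through all values of
the label $d(\cdot)$, whereas changing coordinate $(i,d'_i)$ leaves that label fixed unless
$d'_i=d_i$. The details are in Appendix~\ref{apx:tile}.

\section{Single-Pass Lower Bound for \smmc}\label{sec:lb}
We now construct the hard instance. Throughout this section,
\[
g=\frac q{q-1},\qquad h=\ln g\in\Big[\frac1q,\frac2q\Big],\qquad P=q^2,\qquad N=|\Omega|^P .
\]
The parameter $q$ is a constant that depends on $\epsi$, and $\ell\to\infty$.

\textbf{Construction Overview.}
The stream has $P$ phases, and each phase offers one unit of fresh weight. After each phase, a hidden
$1/q$ fraction of the active parts \emph{stops} and receives no more elements. The elements of the
remaining parts become heavier by the factor $g$. The optimal solution covers each phase using only
the parts that stop there, by means of a hidden tiling. The algorithm cannot afford to store that
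tiling. It must therefore cover the phase with parts that continue, and each such part then forgoes
its heavier future elements.

Each phase is divided into $P$ steps. In each step, the optimal solution takes a hidden random slice
of what remains, and later steps avoid that slice. The slices available to the algorithm are
independent of the hidden ones and of each other, so they overlap.

\textbf{The Function and the Matroid.}
Let $\Lambda=\mathbb Z_q^{[P]\times\code}$. For each phase $j\in[P]$, take a separate copy of
$\Omega^P\times[\ell]\times\Lambda$, with total weight $g^{j-1}$ spread uniformly over its points. The
elements of $\uni$ are the tuples
\[
u=(x,s,j,d,e),\qquad x\in\Omega^P,\quad s,j\in[P],\quad d\in\code,\quad e=(e_1,\ldots,e_s)\in\code^s .
\]
We call $s$ the \emph{step}, $d$ the \emph{direction}, and $e_s$ the \emph{key} of $u$. The
\emph{footprint} of $u$ is the set of pairs $(y,i)\in\Omega^P\times[\ell]$ such that
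\[
(y_j,i)\in L(x_j,d)\quad\text{and}\quad y_t=x_t\ \text{ for all }t\ne j .
\]
The element $u$ covers the points $(y,i,\lambda)$ of copy $j$ for which $(y,i)$ is in its footprint and
\[
\lambda(r,e_r)\ne0\ \text{ for all }r<s,\qquad \lambda(s,e_s)=0 .
\]
Let $f$ be the resulting coverage function. A footprint contains a $q/N$ fraction of all pairs, so
\begin{equation}\label{eq:weight}
f(\{u\})=g^{j-1}\cdot\frac qN\cdot\frac{g^{-(s-1)}}q=\frac{g^{j-s}}N .
\end{equation}
The partition matroid has one part for each pair $(x,s)$, so its rank is $k=NP$. Since
$D^{P+1}\le N$, we have $n\le NP^2D^{P+1}\le k^2$.

\textbf{The Stream.}
Choose \emph{secrets} $d^j\in\code$ and $e^j_s\in\code$, for $j,s\in[P]$, independently and
uniformly. The \emph{stopping time} of $x\in\Omega^P$ is
\[
T(x)=\min\{t\in[P]: d^t(x_t)=0\},
\]
with $T(x)=P+1$ if there is no such $t$. The \emph{candidates} of step $s$ of phase $j$ are the
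elements
\[
\big(x,s,j,d,(e^j_1,\ldots,e^j_{s-1},c)\big)\qquad\text{with } T(x)\ge j\text{ and } d,c\in\code .
\]
Every element of $\uni$ is \emph{kept} independently with probability $1/g=1-1/q$. The stream lists
the kept candidates phase by phase and step by step, in a fixed order within each step. Observe that
the stream up to the end of phase $j$ does not depend on $d^j$. Likewise, the stream up to the end of
step $s$ of phase $j$ does not depend on $e^j_s$.

\textbf{Theoretical Guarantees.}
\begin{theorem}\label{thm:lb}
For every $\epsi>0$ there is $\delta>0$ with the following property. For every sufficiently large $k$,
there are a partition matroid of rank $k$ on at most $k^2$ elements, a coverage function $f$, and a
distribution over streams, such that every single-pass algorithm that uses $k^{1+\delta}$ bits returns
a feasible set of value at least $(\mu+\epsi)\opt$ with probability $o(1)$.
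\end{theorem}
Consequently, no fixed ratio below $1/\mu$ is attainable with $k^{1+o(1)}$ bits, either in expectation
or with constant probability.

\textbf{Overview of Proof.}
Call a candidate of step $s$ of phase $j$ \emph{marked} if its direction is $d^j$ or its key is
$e^j_s$, and \emph{ordinary} otherwise. We show that the optimum is nearly $P$, that the algorithm can
return only a negligible number of marked candidates, and that every independent set of ordinary
candidates has value at most about $\mu P$. For the last claim, we assign a price to each part and a
residual value to each point. The price of a part grows exponentially with its stopping time. Its
average is nevertheless small, because the growth exactly offsets the rate at which parts stop.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
We first bound the optimum from below.

\begin{lemma}\label{lemm:opt}
With probability $1-o(1)$, $\opt\ge(1-3/q)P$.
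\end{lemma}
\begin{proof}
For each part $(x,s)$ with $j=T(x)\le P$, call its candidate in phase $j$ with direction $d^j$ and key
$e^j_s$ \emph{planted}. The planted candidates form an independent set. They also cover disjoint sets
of points. Indeed, consider two of them from the same phase. If their positions $x$ differ, their
footprints are disjoint by Lemma~\ref{lemm:tile}(1). If their steps differ, they require different
values for the first $r$ with $\lambda(r,e^j_r)=0$.

Exactly $Ng^{-(j-1)}/q$ positions stop at time $j$. By \eqref{eq:weight}, the planted candidates have
total weight
\begin{equation}\label{eq:planted}
\sum_{j=1}^P\sum_{s=1}^P\frac{g^{1-s}}q=P(1-g^{-P}).
\end{equation}
Since $g^{-P}\le e^{-q}\le1/q$, the kept ones have expected weight at least $(1-2/q)P$. Each has weight
at most $g^P/N$, so the variance is at most $Pg^P/N=o(1)$. Chebyshev's inequality gives the claim.
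\end{proof}

The next lemma is the only place where the memory bound is used. It holds because each secret is
chosen after the elements it marks have gone by. Its proof is in Appendix~\ref{apx:mem}.

\begin{lemma}\label{lemm:mem}
Consider an algorithm that uses $B$ bits. Let $Y$ be the number of marked candidates in its output if
the output is a subset of the stream, and let $Y=0$ otherwise. Then $\E Y\le qP(P+1)(B/D+1)$.
\end{lemma}

To bound the ordinary candidates, define $\psi(\eta)=1-\eta+\eta\ln\eta$ for $0<\eta\le1$, and
$\psi(\eta)=0$ for $\eta>1$. This function is non-increasing and takes values in $[0,1]$. Maximizing
$1-e^{-v}-\eta v$ over $v\ge0$ shows that
\begin{equation}\label{eq:tangent}
1-e^{-v}\le\psi(\eta)+\eta v\qquad(v\ge0,\ \eta>0).
\end{equation}
Call a positive integer random variable $G$ \emph{geometric} if $\Pr[G>r]=g^{-r}$ for all integers
$r\ge0$. The following calculation, done in Appendix~\ref{apx:calc}, is the source of the constant
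$\mu$.

\begin{lemma}\label{lemm:calc}
Let $G,G'$ be independent and geometric. Put $\rho=\min\{G',P\}$ and $\gamma=e^{-\sqrt{2h\rho}}$. Then
$h\rho\gamma\le1$ and
\[
\E\,\psi(\gamma g^G)+\E[h\rho\gamma]\le\mu+h .
\]
\end{lemma}

\begin{lemma}\label{lemm:ord}
For every choice of the secrets, every independent set $I$ of ordinary candidates satisfies
$f(I)\le(\mu+6/q)P$.
\end{lemma}
\begin{proof}
Split $I$ into $I_0$, the elements $(x,s,j,d,e)$ with $j=T(x)$, and $I_1$, the elements with $j<T(x)$.

\textbf{Elements taken at their stopping time.}
Let $Z$ consist, for every $j$, of the points $(y,i,\lambda)$ of copy $j$ with $T(y)=j$. Each copy
contributes weight $g^{j-1}\cdot g^{-(j-1)}/q=1/q$ to $Z$. An element of $I_0$ from phase $j$ has
$d^j(x_j)=0$ and $d\ne d^j$. By Lemma~\ref{lemm:tile}(2), at most a $1/q$ fraction of its weight lies
outside $Z$. By \eqref{eq:weight}, it has the same weight as the planted candidate of its part. Hence
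the weights of the elements of $I_0$ sum to at most $P$, by \eqref{eq:planted}, and
\begin{equation}\label{eq:I0}
f(I_0)\le 2P/q .
\end{equation}

\textbf{Elements taken earlier.}
Fix a phase $j$, and let $(y,i,\lambda)$ be a uniformly random point of copy $j$. Define
\begin{align*}
\rho&=\min\{s\in[P]:\lambda(s,e^j_s)=0\}, &&\text{with }\rho=P\text{ if there is no such }s,\\
T_j&=\min\{t\in[P]: t>j,\ d^t(y_t)=0\}, &&\text{with }T_j=P+1\text{ if there is no such }t.
\end{align*}
The variables $\rho$ and $T_j$ and the event $T(y)\ge j$ are mutually independent. Moreover, $\rho$ has
the distribution in Lemma~\ref{lemm:calc}, and $T_j-j$ is distributed as $\min\{G,P+1-j\}$ with $G$
geometric. Put
\[
\gamma=e^{-\sqrt{2h\rho}},\qquad \eta_j=\gamma\,g^{T_j-j}.
\]
Let $\nu_j$ count the elements of $I_1$ from phase $j$ whose step is at most $\rho$ and whose
footprint contains $(y,i)$.

Condition on $y$, $i$, and the coordinates $\lambda(s,e^j_s)$ for all $s$. This fixes $\eta_j$ and
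$\nu_j$. Only the $\nu_j$ counted elements can cover the point. One with step $s$ and key $c$ does so
exactly when $\lambda(s,c)=0$. The element is ordinary, so $c\ne e^j_s$, and this coordinate is still
uniform. At most $\nu_j$ independent coordinates are involved, so the point is covered with conditional
probability at most $1-g^{-\nu_j}=1-e^{-h\nu_j}$. If $T(y)<j$, no candidate covers the point. Applying
\eqref{eq:tangent} and summing over the phases gives
\begin{equation}\label{eq:dual}
f(I_1)\le\sum_{j=1}^Pg^{j-1}\,\E\big[\one\{T(y)\ge j\}\,\psi(\eta_j)\big]
+\sum_{j=1}^Pg^{j-1}\,\E[h\,\eta_j\nu_j].
\end{equation}

In the first sum, the event $T(y)\ge j$ has probability $g^{-(j-1)}$. The truncation of $G$ has an
effect with probability $g^{-(P+1-j)}$, and $\psi\le1$. So the first sum is at most
\begin{equation}\label{eq:points}
\sum_{j=1}^P\Big(\E\,\psi(\gamma g^G)+g^{-(P+1-j)}\Big)\le P\,\E\,\psi(\gamma g^G)+q .
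\end{equation}

We split the second sum among the elements of $I_1$. Take one from part $(x,s)$ and phase $j$. Its
footprint has probability $q/N$. On the footprint, $T_j=T(x)$, because $T(x)>j$ and $y_t=x_t$ for
$t>j$. Its contribution is therefore
\[
g^{j-1}\cdot\frac qN\cdot g^{T(x)-j}\cdot\E\big[h\gamma\,\one\{\rho\ge s\}\big]
=\frac qN\,g^{T(x)-1}\,\E\big[h\gamma\,\one\{\rho\ge s\}\big].
\]
This quantity is the price of the part: it does not depend on the phase in which the element was
taken. Each part contributes at most one element. Furthermore,
\[
\frac1N\sum_xg^{T(x)-1}=\sum_{t=1}^P\frac{g^{-(t-1)}}q\,g^{t-1}+g^{-P}g^P=\frac Pq+1,
\qquad \sum_{s=1}^P\one\{\rho\ge s\}=\rho .
\]
So the second sum in \eqref{eq:dual} is at most $(P+q)\,\E[h\rho\gamma]\le P\,\E[h\rho\gamma]+q$.
Together with \eqref{eq:points} and Lemma~\ref{lemm:calc}, this yields
\[
f(I_1)\le(\mu+h)P+2q\le(\mu+4/q)P .
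\]
Adding \eqref{eq:I0} proves the lemma.
\end{proof}

We can now finish. Choose $q$ so that $(\mu+7/q)/(1-3/q)<\mu+\epsi$, and let
$\delta=1/(50q^4\ln q)$. Since $k=q^{2q^3\ell+2}$, the ratio $\ln D/\ln k$ tends to $1/(24q^4\ln q)$.
Thus $B=O(k^{1+\delta})$ implies $B/D=o(k)$. Every element has weight at most $g^P/N=O(1/k)$. By
Lemma~\ref{lemm:mem} and Markov's inequality, with probability $1-o(1)$ the output is infeasible or
its marked candidates have total weight at most $P/q$. In the latter case its value is at most
$(\mu+7/q)P$, by Lemma~\ref{lemm:ord} and subadditivity. Lemma~\ref{lemm:opt} then gives the theorem
for $k=q^{2q^3\ell+2}$.

Consecutive ranks of this form differ by a constant factor. Every other large rank is obtained by
adding parts that each contain one element covering nothing.
\end{proof}

\subsection{Two Variants}\label{sec:variants}
\textbf{Explicit Unweighted Coverage.}
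The function $f$ has exponentially many points, but their total weight is a constant, and there are at
most $(n+1)^k$ independent sets. Sample $O_q(k\log k)$ points in proportion to their weights. By
Hoeffding's inequality and a union bound, some such sample, suitably rescaled, preserves the value of
every independent set up to an additive $1$. Since $P=q^2$, Theorem~\ref{thm:lb} also holds for
unweighted coverage of $O_\epsi(k\log k)$ points.

\textbf{Algorithms That Retain Elements.}
Suppose an algorithm has unlimited memory, but retains at most $B$ elements at a time and can never
return an element it has let go. Each secret is independent of the set retained at the end of its step
or phase, so in expectation it marks at most $B/D$ elements of that set. This replaces
Lemma~\ref{lemm:mem}. The bound $1/\mu$ therefore also applies to randomized online algorithms with
preemption, even if they may keep a shortlist of $k^{1+\delta}$ elements.

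\section{Single-Pass Algorithm for Non-Monotone \smmc}\label{sec:ub}
We next show that, when computation is unlimited, the ratio of \citep{FLNSZ22} does not require
monotonicity. Let $\beta=1.14619\ldots$ be the positive root of $e^\beta=\beta+2$. We assume that loops
of the matroid are discarded on arrival.

\begin{algorithm}[t]
\caption{A deterministic single-pass algorithm for \smmc.}\label{alg:cap}
\begin{algorithmic}[1]
\Procedure{\capl}{$f,k,m$}
\State \textbf{Input:} oracle $f$, a matroid of rank $k$, an integer $m\ge3$
\State $\theta\gets e^{\beta/m}$, $W\gets0$, $A_i\gets\emptyset$ for all integers $i$
\State The \emph{mass} of a stored element $v$ is $a_v=\sum_{i:\,v\in A_i}\theta^i/(mw_v)$; other
elements have mass $0$.
\For{each arriving element $u$}
  \If{$\partial_uF(a)\le0$} set $w_u\gets0$ and skip $u$
  \EndIf
  \State $w_u\gets$ the largest integer power of $\theta$ that is at most $\partial_uF(a)$
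  \State $W\gets\max\{W,w_u\}$, and $b\gets$ the least integer with $\theta^b\ge W/(m^2k)$
  \State Empty every $A_i$ with $i<b$
  \For{$i=b,b+1,\ldots,\log_\theta w_u$}
    \If{$A_i\cup\{u\}$ is independent} add $u$ to $A_i$
    \EndIf
    \If{$a_u\ge1/m$} call $u$ \emph{capped} and leave the inner loop
    \EndIf
  \EndFor
\EndFor
\State \textbf{return} the most valuable independent subset of $\bigcup_iA_i$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\textbf{Algorithm Overview.}
Algorithm~\ref{alg:cap} keeps one independent set $A_i$ for each level $i$. An arriving element joins
the levels that do not yet span it, from the bottom up, until it reaches its own marginal value or its
mass reaches $1/m$. Each insertion at level $i$ adds value about $\theta^i/m$ to the fractional
solution $a$. The algorithm computes $\partial_uF(a)$ and its final answer by enumerating subsets of
the stored elements, which takes exponential time.

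\begin{theorem}\label{thm:ub}
Let $f$ be non-negative and submodular. For every $\epsi\in(0,1)$ and a suitable $m=O(1/\epsi)$,
\capl{} makes one pass, stores $O(\epsi^{-1}k\log(2k/\epsi))$ elements, and returns an independent set
$S$ with $\opt\le(\beta+2+\epsi)f(S)$.
\end{theorem}

\textbf{Proof Overview.}
All masses are small, so by (F1) the fractional solution barely harms an optimal set $O$. The elements
of $O$ that are not stored are either negligible or spanned by the levels below their marginal values.
The stored elements of $O$ may be neither, but the final search can use them directly. We contract
them and round the remaining levels around them. The value recovered in this way pays for the fact
that they were capped. The proof is in Appendix~\ref{apx:ub}.

\section{Conclusion and Future Work}
In a single pass with small memory, a partition matroid is strictly harder than a size constraint.
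The optimal ratio for \smmc{} lies between $2.904$ and $3.147$, with or without monotonicity. Three
questions remain. First, what is the exact constant? Our phases use disjoint sets of points, and
reusing points across phases may give a stronger bound. Second, does a bound above $2$ persist when the
memory is an arbitrary polynomial in $k$? It cannot persist for exponential memory \citep{HKMY22}.
Third, how close to $3.147$ can one come for non-monotone functions in polynomial time, or in the
deterministic linear time studied by \citet{CK23}?

\clearpage
\appendix

\section{Proofs for Section~\ref{sec:tile}}\label{apx:tile}
\begin{proof}[Proof of Lemma~\ref{lemm:tile}]
Draw $D$ words independently and uniformly from $[2q]^\ell$. Two of them agree in $\ell/(2q)$ places on
average. By the Chernoff bound, they agree in more than $\ell/q$ places with probability at most
$e^{-\ell/(6q)}$. There are fewer than $e^{\ell/(6q)}$ pairs, so for some outcome every pair agrees in
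at most $\ell/q$ places. Let $\code$ be such an outcome.

For Property 1, fix $(y,i)$. The $q$ positions $x$ that agree with $y$ outside coordinate $(i,d_i)$
give $d(x)$ each value of $\mathbb Z_q$ once. Exactly one of them has $d(x)=0$.

For Property 2, note that $L(x,d')$ contains $q$ pairs $(y,i)$ for each $i$. If $d'_i\ne d_i$, then
coordinate $(i,d'_i)$ does not occur in the sum that defines $d(\cdot)$, and so $d(y)=d(x)=0$. The
remaining indices $i$ form at most a $1/q$ fraction of $[\ell]$.
\end{proof}

\section{Proofs for Section~\ref{sec:lb}}
\subsection{Proof of Lemma~\ref{lemm:mem}}\label{apx:mem}
\begin{proof}
Fix the random bits of the algorithm. There are $P(P+1)$ secrets, so it suffices to show that each one
marks at most $q(B/D+1)$ of the elements counted by $Y$, in expectation.

Fix a secret $\sigma$. If $\sigma=d^j$, cut the stream at the end of phase $j$, and let $H_c$ be the
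set of candidates of that phase with direction $c$. If $\sigma=e^j_s$, cut the stream at the end of
step $s$ of phase $j$, and let $H_c$ be the set of candidates of that step with key $c$. Condition on
all other secrets. Condition also on which elements of $\uni$ are kept in the steps after the cut.

Under this conditioning, the sets $H_c$, $c\in\code$, are fixed and disjoint, and $\sigma$ marks
exactly $H_\sigma$. The state of the algorithm at the cut is a function of which earlier elements are
kept, and these choices are independent of $\sigma$. The stream after the cut is a function of
$\sigma$. Hence the output is a function $S(z,\sigma)$ of the state $z$ at the cut and of $\sigma$.

For each possible state $z$ and each $c\in\code$, let $Y(z,c)=|S(z,c)\cap H_c|$ if every element of
this intersection is kept, and let $Y(z,c)=0$ otherwise. A fixed set of $r$ elements is kept with
probability $g^{-r}$, so $\E\,g^{Y(z,c)}\le2$. For fixed $z$, these variables depend on disjoint sets
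of elements and are therefore independent. Summing over the at most $2^B$ states,
\[
\E\max_z\,g^{\sum_cY(z,c)}\le2^{B+D}.
\]
By Jensen's inequality and $h\ge1/q$,
\[
\E\max_z\sum_cY(z,c)\le\frac{(B+D)\ln2}{h}\le q(B+D).
\]
Finally, $\sigma$ is uniform on $\code$ and independent of the elements kept before the cut. So, for
the actual state $z$, we have $\E\,Y(z,\sigma)\le q(B+D)/D$. When the output is a subset of the stream,
$Y(z,\sigma)$ is the number of its elements that $\sigma$ marks.
\end{proof}

\subsection{Proof of Lemma~\ref{lemm:calc}}\label{apx:calc}
\begin{proof}
Let $\tau,\tau'$ be independent exponential variables of mean $1$. We may take
$G=\lceil\tau/h\rceil$ and $G'=\lceil\tau'/h\rceil$. Then $g^G\ge e^\tau$ and $h\rho\le\tau'+h$.

Condition on $\rho$ and put $z=\sqrt{2h\rho}$. Then $\gamma=e^{-z}$ and
$h\rho\gamma=\frac{z^2}2e^{-z}\le1$. Since $\psi$ is non-increasing and vanishes on $[1,\infty)$,
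\begin{align*}
\E[\psi(\gamma g^G)\mid\rho]
&\le\int_0^z\psi(e^{t-z})\,e^{-t}\,dt
=\int_0^z\big(e^{-t}-e^{-z}-(z-t)e^{-z}\big)\,dt\\
&=1-e^{-z}\Big(1+z+\frac{z^2}2\Big).
\end{align*}
Adding $h\rho\gamma$ gives $\Phi(h\rho)$, where
\[
\Phi(t)=1-\big(1+\sqrt{2t}\big)e^{-\sqrt{2t}},\qquad \Phi(0)=0,\qquad
\Phi'(t)=e^{-\sqrt{2t}}\in(0,1].
\]
Therefore
\[
\E\,\Phi(h\rho)\le\E\,\Phi(\tau')+h=\int_0^\infty\Phi'(t)\,e^{-t}\,dt+h=\mu+h .
\]
For the second expression in \eqref{eq:mu}, substitute $t=z^2/2$ and use
$\int_0^\infty(1+z)e^{-z-z^2/2}\,dz=1$. The remaining integral is the Mills ratio of the standard
normal distribution at $1$, which equals $0.655679\ldots$.
\end{proof}

\section{Proofs for Section~\ref{sec:ub}}\label{apx:ub}
\begin{proof}[Proof of Theorem~\ref{thm:ub}]
At any time, at most $1+\log_\theta(m^2k)=O(m\log(mk))$ levels are nonempty, and each holds at most $k$
elements. This gives the memory bound. If $W$ remains $0$, then every singleton has non-positive gain,
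and the returned set $\emptyset$ is optimal. So assume that $W>0$ at the end.

\textbf{Notation.}
Let $A_i$, $a$, $b$ and $W$ have their final values, and let $K=\bigcup_iA_i$. Let $\bar a_u$ be the
mass of $u$ just after it is processed. Each insertion adds mass at most $1/m$, so
$a\le\bar a\le(2/m)\one$. Put
\[
\kappa=\theta^{-m}=e^{-\beta},\qquad \beta_m=m(\theta-1)\ge\beta>1 .
\]
Let $R$ be the rank function of the matroid. For an independent set $J\subseteq K$, define
\[
r_i(J)=R(A_i\cup J)-|J|,\qquad V_J=\frac1m\sum_{i\ge b}\theta^i\,r_i(J),\qquad V=V_\emptyset .
\]
Then $V_J\le V$. Each level receives at most $k$ insertions during the whole run, and an insertion at
level $i$ contributes $\theta^i/m$ to $\ip w{\bar a}$. Also $W\le\max_uf(\{u\})\le\opt$. Hence
\begin{equation}\label{eq:total}
\ip w{\bar a}\le V+\frac km\sum_{i<b}\theta^i\le V+k\theta^b,\qquad
k\theta^b\le\frac{\theta\,\opt}{m^2}.
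\end{equation}

When $u$ arrives, the mass of each earlier element $v$ lies between $a_v$ and $\bar a_v$. Since
$\partial_uF$ is non-increasing, this has two consequences.
\begin{itemize}
\item[(i)] If $u\in K$, $z\le a$, and $z$ vanishes on the elements after $u$, then
$\partial_uF(z)\ge w_u$.
\item[(ii)] If $z\ge\bar a$ on the elements before $u$, then $\partial_uF(z)\le\theta w_u$.
\end{itemize}

\begin{lemma}\label{lemm:round}
For every independent $J\subseteq K$, there is a vector $t$ with $0\le t\le a$ such that
$t\vee\one_J$ lies in the matroid polytope and $\ip wt\ge(1-\kappa)V_J$.
\end{lemma}
\begin{proof}
Levels are filled from the bottom up, so $A_i$ spans $A_{i+1}$ for all $i\ge b$. For each residue class
modulo $m$, start from $J$ and scan the levels $i\ge b$ of that class from the top down. Pick each
element that can be added while keeping the set independent. After level $i$, the set is a basis of
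the span of $A_i\cup J$. Thus exactly $r_i(J)-r_{i+m}(J)$ elements are picked at level $i$.

Let $t_v$ be the sum of $\theta^i/(mw_v)$ over the levels $i$ at which $v$ is picked. Then $t\le a$.
Each term is at most $1/m$, and $v$ is picked at most once per class. So $t\vee\one_J$ is at most the
average of the indicator vectors of $m$ independent sets. Finally,
\[
\ip wt=\frac1m\sum_{i\ge b}\theta^i\big(r_i(J)-r_{i+m}(J)\big)\ge(1-\theta^{-m})V_J .\qedhere
\]
\end{proof}

Apply Lemma~\ref{lemm:round} with $J=\emptyset$, and raise the coordinates from $0$ to $t$ in order of
arrival. By (F2) and (i),
\begin{equation}\label{eq:lower}
f(S)\ge F(t)\ge\ip wt\ge(1-\kappa)V .
\end{equation}
Now let $O$ be an optimal solution, and let $J=O\cap K$.

\begin{lemma}\label{lemm:lost}
$\sum_{o\in O\setminus K}w_o\le\beta_mV_J+mk\theta^b$.
\end{lemma}
\begin{proof}
Suppose that $o\in O\setminus K$ was capped. All levels that it joined are below $b$, so
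\[
\frac1m\le\sum_{i<b}\frac{\theta^i}{mw_o}=\frac{\theta^b}{\beta_mw_o},
\]
and hence $w_o\le m\theta^b$.

If $o\in O\setminus K$ was not capped, then $A_i$ spans $o$ whenever $i\ge b$ and $\theta^i\le w_o$.
Since $O$ is independent, at most $r_i(J)$ uncapped elements of $O\setminus K$ have $w_o\ge\theta^i$.
Each uncapped element satisfies
\[
w_o\le\theta^b+(\theta-1)\sum_{i\ge b:\ \theta^i\le w_o}\theta^i .
\]
Summing these bounds over the at most $k$ elements of $O\setminus K$ proves the lemma.
\end{proof}

Let $t$ now be the vector given by Lemma~\ref{lemm:round} for $J=O\cap K$. Raise the coordinates from
$t\vee\one_J$ to $\bar a\vee\one_O$ in order of arrival. By (F1) and (ii), followed by (F2),
\eqref{eq:total} and Lemmas~\ref{lemm:round} and~\ref{lemm:lost},
\begin{align*}
\Big(1-\frac2m\Big)\opt\le F(\bar a\vee\one_O)
&\le F(t\vee\one_J)+\theta\ip w{\bar a-t}+\theta\sum_{o\in O\setminus K}w_o\\
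&\le f(S)+\theta\big(V+(\beta_m-1+\kappa)V_J+(m+1)k\theta^b\big)\\
&\le f(S)+\theta(\beta_m+\kappa)V+\frac{\theta^2(m+1)}{m^2}\,\opt .
\end{align*}
The last line uses $V_J\le V$ and $\beta_m-1+\kappa>0$. By \eqref{eq:lower},
\[
\big(1-O(1/m)\big)\opt\le\theta\,\frac{1+\beta_m}{1-\kappa}\,f(S).
\]
We have $\theta=1+O(1/m)$ and $\beta_m=\beta+O(1/m)$. Since $e^\beta=\beta+2$, we also have
$(1+\beta)/(1-\kappa)=\beta+2$. A suitable $m=O(1/\epsi)$ completes the proof.
\end{proof}

\end{document}
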